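\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Biholomorphic mappings between worm domains]{Irregularity of Biholomorphic Mappings\\ between Worm Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct bounded pseudoconvex domains in $\C^n$, $n\ge2$, with boundaries of class $C^{1,\alpha}$, which are biholomorphic although no biholomorphism between them extends continuously to the boundary. One of the two boundaries can be of class $C^m$ for any given $m$. The domains are a worm and a dual domain, in which the normal direction and the critical annulus have exchanged roles. For worm domains in $\C^2$ we determine exactly how much smoothness this phenomenon allows. When both boundaries are of class $C^{1,\alpha}$, the critical exponent is $\alpha=(\sqrt5-1)/2$.
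\end{abstract}
\maketitle

\section{Introduction}

For $z=(z_1,z_2,z')\in\C\times\C^*\times\C^{n-2}$, $n\ge2$, put $t=\log|z_2|^2$. Let $\kappa,\lambda>0$ and $k>1$ be real numbers, and let $\mu=\pi/(2\lambda)$. Let $\eta$ be a continuous function on an interval $I=[-\mu-\eps,\mu+\eps]$ such that
\begin{itemize}
\item $\eta=0$ on $[-\mu,\mu]$, and $\eta$ increases strictly with $|t|$ on each of the two remaining intervals;
\item $\eta(t)\le C(|t|-\mu)^k$ for $|t|\ge\mu$.
\end{itemize}
Set
\[
\rho_0(z)=\eta(t)+|z'|^2-\Re\big(z_1e^{-i\kappa t}\big).
\]
We call a bounded domain $\Omega\subset\C^n$ a \emph{worm of type $(\kappa,\lambda)$ and order $k$} if, for some such $\eta$, the following hold.
\begin{itemize}
\item[(W1)] $\Omega$ is invariant under rotations of $z_2$, $z_2\ne0$ on $\ov\Omega$, and $z_2:\Omega\to\C^*$ induces an isomorphism of fundamental groups.
\item[(W2)] $z_1e^{-i\kappa t}\notin(-\infty,0]$ on $\Omega$.
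\item[(W3)] $b\Omega$ is $C^\infty$ and strongly pseudoconvex wherever $z_1\neq0$.
\item[(W4)] There is $C>0$ such that, when $|z_1|$ is small enough,
\[
t\in I,\ \ \rho_0(z)<-C|z_1|^k\quad\Longrightarrow\quad z\in\Omega\quad\Longrightarrow\quad t\in I,\ \ \rho_0(z)\le C|z_1|^k .
\]
\end{itemize}
The boundary of a worm contains the critical annulus $\{(0,z_2,0):|t|\le\mu\}$. Along it the normal turns through the angle $\pi\kappa/\lambda$, the \emph{total winding}. The domains of Diederich and Forn\ae ss \cite{DF} are worms of type $(1,\lambda)$ and order $2$. More generally, if $k\le2$, then (W4) holds whenever $\Omega$ has, near $z_1=0$, a defining function $\rho_0+o(|z_1|)$ of class $C^{1,k-1}$.

Much of the interest in these domains comes from the following facts.
\begin{itemize}
\item[(i)] A biholomorphism between smooth bounded pseudoconvex domains extends smoothly to the boundary if the Bergman projection of one of them preserves smoothness up to the boundary \cite{BL,Bell}.
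\item[(ii)] On the Diederich--Forn\ae ss worm the Bergman projection is unbounded on the Sobolev space $H^s$ for $s\ge\lambda$ \cite{Ba92}, and it does not preserve smoothness \cite{Christ}.
\item[(iii)] On the unbounded worms, whose winding is infinite, it is bounded on none of the spaces $H^{s,p}$, $s\ge0$, $1<p<\infty$, other than $L^2$ \cite{KPS,KMPS}.
\end{itemize}
Thus winding defeats the main method for extending biholomorphic mappings. Our aim is to show that it can defeat the extension itself, and to find how smooth a worm can be when this happens.

For real $k>1$ write $k=j+\sigma$ with $j$ an integer and $0<\sigma\le1$, and put $\Lambda^k=C^{j,\sigma}$. Let $\varphi=(1+\sqrt5)/2$, so that $\varphi(\varphi-1)=1$. Our two main results are the following.

\begin{thm}\label{thm1}
Let $n\ge2$, and let $k_1,k_2>1$ satisfy
\begin{equation}\label{cond}
k_1(k_1-1)\,k_2(k_2-1)\le1 .
\end{equation}
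There are bounded pseudoconvex domains $\Omega_1,\Omega_2\subset\C^n$ and a biholomorphism $F:\Omega_1\to\Omega_2$ with the following properties.
\begin{itemize}
\item[(i)] $b\Omega_j$ is of class $\Lambda^{k_j}$. It is $C^\infty$ and strongly pseudoconvex outside $\cA_j=b\Omega_j\cap\{z_1=0\}$. If $n=2$, then $\Omega_j$ is a worm of order $k_j$.
\item[(ii)] The cluster set of $F$ at each point of $\cA_1$ is all of $\cA_2$, and that of $F^{-1}$ at each point of $\cA_2$ is all of $\cA_1$. Neither $\cA_1$ nor $\cA_2$ is a single point.
\item[(iii)] Unless $n=2$ and $k_1=k_2=\varphi$, no biholomorphism $\Omega_1\to\Omega_2$ or $\Omega_2\to\Omega_1$ extends continuously to the closure.
\item[(iv)] If $n=2$ and $k_1=k_2=\varphi$, then $\Omega_1=\Omega_2$ and $F$ is an involution.
\end{itemize}
\end{thm}

In particular both boundaries can be of class $C^{1,\alpha}$ with $\alpha=\varphi-1=0.618\ldots$ Alternatively, for any integer $m$, one of them can be of class $C^m$ and the other of class $C^{1,\alpha}$ for some $\alpha>0$. Among worms in $\C^2$, condition \eqref{cond} cannot be improved.

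\begin{thm}\label{thm2}
Let $\Omega_j\subset\C^2$ be a worm of type $(\kappa_j,\lambda_j)$ and order $k_j$, $j=1,2$, and let $\Phi:\Omega_1\to\Omega_2$ be a biholomorphism. Then one of the following holds.
\begin{itemize}
\item[(i)] $(\kappa_2,\lambda_2)=(\kappa_1,\lambda_1)$, and there is a unimodular constant $\gamma$ such that $\Phi$ has the nontangential limit $(0,\gamma z_2)$ at every point $(0,z_2)$ of the open critical annulus of $\Omega_1$.
\item[(ii)] $(\kappa_2,\lambda_2)=(\lambda_1,\kappa_1)$, $\Phi$ has a limit along the inner normal at none of these points, and $\nu=\lambda_1/\kappa_1$ satisfies
\begin{equation}\label{nu}
k_2(k_1-1)\le\nu\le\frac1{k_1(k_2-1)} .
\end{equation}
\end{itemize}
In particular, (i) holds whenever \eqref{cond} fails.
\end{thm}

In one variable, a conformal map between Jordan domains extends to a homeomorphism of the closures, by Carath\'eodory's theorem. In several variables the corresponding question has a long history, for which we refer to the survey \cite{Fo}. Continuous extension holds for $C^2$ strongly pseudoconvex domains \cite{He}, and Fefferman \cite{Fe} proved smooth extension when their boundaries are $C^\infty$. The closest negative results known to us are those of Fridman \cite{Fr}, for domains in $\C^2$ with piecewise smooth boundary, and of Barrett \cite{Ba86}, for smoothly bounded domains in non-Stein complex surfaces. We know of no earlier example in which both domains are bounded in $\C^n$ and have $C^1$ boundary. The automorphisms of the Diederich--Forn\ae ss worm were determined by Chen \cite{Chen}.

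Several ingredients of our proofs are borrowed. Twisting by a complex power of the normal coordinate is in the spirit of \cite{Ba86}. Rescaling a worm to a Levi-flat model goes back to \cite{Ba92}, the model having appeared in \cite{Ki}; its disc bundle structure is exploited in \cite{ADF}. Worms in $\C^n$ with an added term $|z'|^2$ were introduced in \cite{BS}. The new point is that the two factors of the universal cover of the model can be exchanged, and that one domain can be given a differentiable boundary in both of the resulting embeddings.

Section~\ref{sec2} contains the construction. In Section~\ref{sec3} we study scaling limits of biholomorphisms between worms, and in Section~\ref{sec4} we prove the two theorems. Section~\ref{sec5} describes what remains undecided by this work.

\section{The worm and its dual}\label{sec2}

Wherever $z_2\neq0$ and $z_1e^{-i\kappa t}\notin(-\infty,0]$, the function
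\[
L(z)=\log\big(z_1e^{-i\kappa t}\big)+i\kappa t
\]
of \cite{KPS,KMPS}, with the principal logarithm, is a holomorphic branch of $\log z_1$. We write
\begin{equation}\label{coord}
\begin{gathered}
r=|z_1|,\qquad L=s+i\theta,\qquad w=e^{-L/2}z',\\
\zeta_1=L-2i\kappa\log z_2,\qquad \zeta_2=2i\lambda\log z_2,\\
p=\Im\zeta_1=\theta-\kappa t,\qquad q=\Im\zeta_2=\lambda t .
\end{gathered}
\end{equation}
For each local branch of $\log z_2$, the functions $(\zeta_1,w,\zeta_2)$ are holomorphic coordinates.

In this section we fix $k_1,k_2>1$ and $\nu$ satisfying \eqref{nu}, which is possible exactly when \eqref{cond} holds. We use \eqref{coord} with $(\kappa,\lambda)=(1,\nu)$. Let
\[
U=\big\{\nu|t|<\pi,\ z_1e^{-it}\notin(-\infty,0]\big\},\qquad
U^*=\big\{|t|<\pi,\ z_1e^{-i\nu t}\notin(-\infty,0]\big\}.
\]
The functions $(s,p,q,w,\arg z_2)$ identify $U$ with $\R\times(-\pi,\pi)^2\times\C^{n-2}\times S^1$. Define
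\begin{equation}\label{F}
F(z)=\Big(e^{\nu L(z)},\ \frac{e^{-iL(z)/2}}{z_2},\ e^{-L(z)/2}z'\Big),\qquad z\in U .
\end{equation}
If $\xi=F(z)$ and $t^*=\log|\xi_2|^2$, then
\begin{equation}\label{Fcoord}
t^*=p,\qquad \xi_1e^{-i\nu t^*}=r^\nu e^{iq},\qquad \xi'=w,\qquad \arg\xi_2=-\tfrac s2-\arg z_2 .
\end{equation}
Hence $F$ is a biholomorphism of $U$ onto $U^*$. The angle $p$ gives the direction of $z_1$ relative to the normal, while $q$ gives the position across the annulus. The map $F$ exchanges these roles.

We now shape the domain. By a \emph{$(k,k')$-profile}, $k,k'>1$, we mean a function $g\in C^\infty(\R)$ with $g'<0<g''$ and
\[
g(B)=|B|^{k}\ \text{ for }B\le-1,\qquad g(B)=-B^{1/k'}\ \text{ for }B\ge1 .
\]
Profiles exist, because the slope $-1$ of the chord from $(-1,1)$ to $(1,-1)$ lies strictly between $g'(-1)=-k$ and $g'(1)=-1/k'$. The inverse function $g^{-1}$ is a $(k',k)$-profile. If $k=k'$ we can arrange that $g^{-1}=g$: write the curve $A=g(B)$ as $A+B=f(A-B)$ and replace $f$ by its even part.

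Fix a $(k_1,k_2)$-profile $g$, with $g=g^{-1}$ if $k_1=k_2$. Let $m_1,m_2>0$ be the solution of
\[
k_1m_2-m_1=1,\qquad k_2m_1-m_2=\nu .
\]
On $U$ put
\[
a=\cos p-|w|^2,\qquad b=\cos q,\qquad A=r^{-m_1}a,\qquad B=r^{-m_2}b,
\]
and define
\begin{equation}\label{D}
D=\{z\in U:\ r<1,\ A>g(B)\}=\{z\in U:\ r<1,\ B>g^{-1}(A)\}.
\end{equation}
Since $a,b\le1$, on the closure of $D$ in $U\cap\{r<1\}$ we have
\begin{equation}\label{loc}
a\ge-r^{\nu/k_2},\qquad b\ge-r^{1/k_1}.
\end{equation}
In particular $|w|^2\le2$ there, and each slice of $D$ on which $s$ is constant is relatively compact in $U$.

By \eqref{Fcoord}, $ra=\Re(z_1e^{-it})-|z'|^2$ and $r^\nu b=\Re(\xi_1e^{-i\nu t^*})$. So the two inequalities in \eqref{D} read $\rho_1(z)<0$ and $\rho_2(\xi)<0$, where
\begin{equation}\label{rho}
\begin{aligned}
\rho_1(z)&=\Gamma_1(z_1,\cos\nu t)+|z'|^2-\Re\big(z_1e^{-it}\big),\\
\rho_2(\xi)&=\Gamma_2\big(\xi_1,\cos t^*-|\xi'|^2\big)-\Re\big(\xi_1e^{-i\nu t^*}\big),
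\end{aligned}
\end{equation}
and
\[
\Gamma_1(z,b)=|z|^{k_1m_2}g\big(b|z|^{-m_2}\big),\qquad
\Gamma_2(z,a)=|z|^{k_2m_1/\nu}g^{-1}\big(a|z|^{-m_1/\nu}\big).
\]

\begin{lem}\label{reg}
Let $g$ be a $(k,k')$-profile and $m>0$, and suppose that $d:=km-m/k'\ge k$. For $z\in\C$, $|z|<1$, and $b\in\R$ set
\[
\Gamma(z,b)=|z|^{km}g\big(b|z|^{-m}\big)\quad(z\ne0),\qquad \Gamma(0,b)=\max(-b,0)^k .
\]
Then $\Gamma$ is locally of class $\Lambda^k$, and $\Gamma$ and its gradient vanish on $Z=\{0\}\times[0,\infty)$. Moreover $\Gamma(z,b)=\Gamma(0,b)+O(|z|^k)$ for bounded $b$.
\end{lem}

\proof
The hypothesis gives $m>1$. Hence
\[
\delta(z,b)=\max\{|z|^m,\,-b,\,\min(|z|,b)\}
\]
is a Lipschitz function that vanishes exactly on $Z$. Outside $Z$ the function $\Gamma$ is smooth. We claim that, for bounded $b$, its derivatives of any order $i\ge0$ satisfy
\begin{equation}\label{whit}
|\nabla^i\Gamma|\le C_i\,\delta^{k-i}.
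\end{equation}
If $b\le-|z|^m$, then $\Gamma=|b|^k$ and $\delta=|b|$, and \eqref{whit} is clear. If $|b|\le|z|^m$, then $\delta=|z|^m$, and by homogeneity
\[
|\nabla_z^h\partial_b^l\Gamma|\le C|z|^{km-h-ml}\le C|z|^{m(k-h-l)} .
\]
If $b\ge|z|^m$, then $\Gamma=-|z|^db^{1/k'}$ and $\delta=\min(|z|,b)$, so that $|\nabla^i\Gamma|\le C|\Gamma|\delta^{-i}$. Here $|\Gamma|\le C|z|^k$ because $d\ge k$, and $|\Gamma|\le b^{d/m+1/k'}=b^k$. This proves \eqref{whit}.

Write $k=j+\sigma$ with $0<\sigma\le1$. Since $\delta\le C\operatorname{dist}(\cdot,Z)$, \eqref{whit} shows that $\Gamma\in C^j$, with all derivatives of order at most $j$ vanishing on $Z$. Let $P,Q$ be two points and let $c>0$ be small. If $|P-Q|\le c\,\delta(P)$, then $\delta\approx\delta(P)$ on the segment $PQ$, and \eqref{whit} with $i=j+1$ gives
\[
|\nabla^j\Gamma(P)-\nabla^j\Gamma(Q)|\le C|P-Q|^\sigma .
\]
Otherwise $\delta(P),\delta(Q)\le C|P-Q|$, and the same bound follows from \eqref{whit} with $i=j$.

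Finally, $\Gamma(z,b)=\Gamma(0,b)$ in the first of the three regions, while in the other two both terms are $O(|z|^k)$.
\endproof

For $\Gamma_1$ and $\Gamma_2$ the exponent $d$ is, respectively,
\begin{equation}\label{dd}
d_1=1+\frac{\nu}{k_2},\qquad d_2=1+\frac1{\nu k_1}.
\end{equation}
The conditions $d_1\ge k_1$ and $d_2\ge k_2$ are precisely \eqref{nu}. Thus $\rho_j$ is of class $\Lambda^{k_j}$.

\begin{lem}\label{levi}
At its points in $U$ with $r$ sufficiently small, $bD$ is $C^\infty$ and strongly pseudoconvex.
\end{lem}

\proof
Let $\mathcal R$ be the vector field that generates the dilations of $(p,q,w)$, with $s$ and $\arg z_2$ fixed. Then
\begin{equation}\label{radial}
\mathcal Ra=-p\sin p-2|w|^2\le0,\qquad \mathcal Rb=-q\sin q\le0 .
\end{equation}
Both vanish only on the \emph{axis} $(p,q,w)=0$, whose points with $r<1$ lie in $D$. So $\mathcal R(g(B)-A)>0$ at the boundary points in question, and $bD$ is smooth there.

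Fix such a point $P$. Near $P$ use the holomorphic coordinates $u=e^{\zeta_1}$, $v=e^{\zeta_2}$, $y=e^{\zeta_1/2}w$. With $\sigma_1=\Re u-|y|^2$ and $\sigma_2=\Re v$ we have
\[
r=|u||v|^{1/\nu},\qquad a=\sigma_1/|u|,\qquad b=\sigma_2/|v| .
\]
We first redefine $A$ and $B$, if necessary, so that near $P$
\[
D=\{A>g(B)\},\qquad A=e^{-h_1}\sigma_1,\qquad B=e^{-h_2}\sigma_2,\qquad |B(P)|\le2,
\]
with $h_1,h_2$ pluriharmonic. There are three cases.
\begin{itemize}
\item[(a)] If $|B(P)|\le2$, keep $A$ and $B$. Then $h_1=\log|u|+m_1s$ and $h_2=\log|v|+m_2s$.
\item[(b)] If $B(P)<-2$, then $D=\{ra>|b|^{k_1}\}$ near $P$. Take $A=\eps^{-k_1}ra$ and $B=b/\eps$, with the constant $\eps>0$ chosen so that $B(P)=-2$. Up to constants, $h_1=-\nu^{-1}\log|v|$ and $h_2=\log|v|$.
\item[(c)] If $B(P)>2$, then $D=\{a>-(r^\nu b)^{1/k_2}\}$ near $P$. Take $A=a/\eps$ and $B=\eps^{-k_2}r^\nu b$, with $\eps>0$ chosen so that $B(P)=2$. Up to constants, $h_1=\log|u|$ and $h_2=-\nu\log|u|$.
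\end{itemize}
Let $\eps_1=e^{h_1}/|u|$ and $\eps_2=e^{h_2}/|v|$, evaluated at $P$. In case (a), $\eps_j=r^{m_j}$. By \eqref{loc}, $\eps_2=\eps\le r^{1/k_1}$ in case (b), and $\eps_1=\eps\le r^{\nu/k_2}$ in case (c). So $\eps_1$ is small whenever $h_1,h_2$ depend on $u$, and $\eps_2$ is small whenever they depend on $v$.

Let $X=(X_u,X_y,X_v)$ be a complex tangent vector at $P$, so that $XA=g'(B)XB$, where $Xf=\partial f(X)$. Put
\[
N^2=|XB|^2+e^{-h_1}|X_y|^2,\qquad E=|Xh_1|+|Xh_2| .
\]
We have
\[
e^{-h_1}\big(\tfrac12X_u-\ov y\cdot X_y\big)=XA+A\,Xh_1,\qquad \tfrac12e^{-h_2}X_v=XB+B\,Xh_2 .
\]
Since $|y|^2\le2|u|$, it follows that
\begin{equation}\label{XuXv}
|X_u/u|\le C\big(\eps_1+\eps_1^{1/2}\big)(N+E),\qquad |X_v/v|\le C\eps_2(N+E),
\end{equation}
with $C$ independent of $P$. In each of the three cases this gives $E\le o(1)(N+E)$, hence $E\le o(1)N$, uniformly as $r\to0$. In particular $N>0$ if $X\ne0$.

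Let $\cL f$ denote the Levi form of $f$ at $P$, evaluated on $X$. If $h$ is pluriharmonic and $f=e^{-h}\sigma$, then
\[
\cL f=e^{-h}\cL\sigma-2\Re\big(Xf\,\ov{Xh}\big)-f|Xh|^2 .
\]
Also $\cL\sigma_1=-|X_y|^2$, $\cL\sigma_2=0$, and $g''\ge c>0$ on $[-2,2]$. Therefore
\[
\cL\big(g(B)-A\big)\ge g''(B)|XB|^2+e^{-h_1}|X_y|^2-C(NE+E^2)\ge(c'-o(1))N^2,
\]
with $c'>0$. The lemma follows.
\endproof

It remains to close the domain off at a small value of $r$. From now on $A$ and $B$ have their original meaning.

\begin{prop}\label{domains}
There is a domain $\Omega_1\subset D$, equal to $D$ where $r$ is small, such that the following hold, with $\Omega_2=F(\Omega_1)$.
\begin{itemize}
\item[(i)] $\Omega_1$ is a worm of type $(1,\nu)$ and order $k_1$. If $n=2$, then $\Omega_2$ is a worm of type $(\nu,1)$ and order $k_2$.
\item[(ii)] $\Omega_j$ is bounded and pseudoconvex, with boundary of class $\Lambda^{k_j}$. The boundary is $C^\infty$ and strongly pseudoconvex outside $\cA_j=b\Omega_j\cap\{z_1=0\}$, and
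\[
\cA_1=\big\{(0,z_2,0):\nu|t|\le\tfrac\pi2\big\},\qquad
\cA_2=\big\{(0,\xi_2,\xi'):|t^*|\le\tfrac\pi2,\ |\xi'|^2\le\cos t^*\big\}.
\]
\item[(iii)] If $n=2$, $k_1=k_2$ and $\nu=1$, then $\Omega_2=\Omega_1$ and $F\circ F=\mathrm{id}$.
\end{itemize}
\end{prop}

\proof
Fix $s_0<0$ such that Lemma \ref{levi} applies for $s\le s_0$. The function
\[
\varrho=\big(g(B)-A\big)+\big(g^{-1}(A)-B\big)
\]
is a defining function of $D$ in $U\cap\{r<1\}$. By \eqref{radial}, $\mathcal R\varrho>0$ off the axis. For $M$ large, $\hat\varrho=e^{M\varrho}-1$ is strictly plurisubharmonic in a neighborhood $V$ of the compact set $bD\cap\{s_0-24\le s\le s_0\}$. The function
\[
\chi=s-s_0+p^2+q^2+|w|^2
\]
is strictly plurisubharmonic on $U$, and $\mathcal R\chi>0$ off the axis.

Let $\max_\delta$ be a regularized maximum of two variables. Thus it is smooth, convex and nondecreasing in each variable, its two partial derivatives have sum $1$, and $\max\le\max_\delta<\max+\delta$, with $\max_\delta=\max$ when the arguments differ by at least $\delta$. Choose $\delta\in(0,1)$ so small that the set $\{-2\delta\le\hat\varrho\le0,\ s_0-24\le s\le s_0\}$ lies in $V$ and misses the axis. Put
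\[
\Omega_1=\{z\in U:\ \textstyle\max_\delta(\hat\varrho,\chi)<0\}\subset D\cap\{s<s_0\}.
\]

On $\ov D\cap\{s\le s_0-24\}$ we have $\chi<-2$ and $\hat\varrho>-1$. So $\Omega_1$ agrees with $D$ for $s\le s_0-24$. Consider a boundary point with $s\ge s_0-24$. If $\hat\varrho<-2\delta$ there, then $\max_\delta(\hat\varrho,\chi)=\chi$ nearby. Otherwise the point lies in $V$ and off the axis, so $\max_\delta(\hat\varrho,\chi)$ is strictly plurisubharmonic near it and has positive $\mathcal R$-derivative. Hence $b\Omega_1\cap U$ is smooth and strongly pseudoconvex, and so is its image $b\Omega_2\cap U^*$.

The function $\max_\delta(\hat\varrho,\chi)$ is nondecreasing along $\mathcal R$, and on the axis it is negative exactly when $s<s_0$. So $\Omega_1$ retracts by deformation onto this part of the axis, which is $(-\infty,s_0)\times S^1$. Thus $\Omega_1$ is connected and satisfies (W1) and (W2).

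By \eqref{loc} both domains are bounded, and their remaining boundary points lie in $\{z_1=0\}$. For small $r$ we have
\[
\Omega_1=\{\nu|t|<\pi,\ \rho_1<0\}.
\]
Indeed, if $z_1e^{-it}=-r\le0$, then $\rho_1\ge r-r^{d_1}\ge0$, so these inequalities force $z\in U$. In the same way $\Omega_2=\{|t^*|<\pi,\ \rho_2<0\}$ for small $|\xi_1|$. By \eqref{loc}, the closures stay away from $\nu|t|=\pi$ and $|t^*|=\pi$.

In these ranges, the zero sets of $\rho_1$ and $\rho_2$ in $\{z_1=0\}$ are the sets displayed in (ii). By Lemma \ref{reg}, the gradient of $\Gamma_j$ vanishes at the corresponding points, so $d\rho_j\ne0$ there. Hence $b\Omega_j$ is of class $\Lambda^{k_j}$.

The last assertion of Lemma \ref{reg} gives (W4) for $\Omega_1$, with $\eta(t)=\max(-\cos\nu t,0)^{k_1}$. If $n=2$, it also gives (W4) for $\Omega_2$, with $\eta(t)=\max(-\cos t,0)^{k_2}$, and (W1), (W2) for $\Omega_2$ follow from \eqref{Fcoord}.

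An open subset of a Stein manifold that is locally pseudoconvex at each of its boundary points is Stein \cite{DG}. Applied in $\C^*\times\C^{n-1}$, this shows that $\Omega_1$ and $\Omega_2$ are pseudoconvex.

In the situation of (iii) we have $U^*=U$, $m_1=m_2$ and $g=g^{-1}$. The map $F$ is an involution that fixes $s$ and exchanges $p$ and $q$. It therefore preserves $\hat\varrho$ and $\chi$.
\endproof

\section{Scaling limits on worm domains}\label{sec3}

Let $\Omega\subset\C^n$ be a worm of type $(\kappa,\lambda)$. By (W1) and (W2), the functions $(\zeta_1,w,\zeta_2)$ of \eqref{coord} identify its universal cover with a domain $\wt\Omega\subset\C^n$. Let $\varpi:\wt\Omega\to\Omega$ be the covering map.

For $c=(c_1,c_2)\in\R^2$ let $T_c$ be the translation of $(\zeta_1,\zeta_2)$ by $c$. It increases $s$ by $s(c)=c_1+\kappa c_2/\lambda$. The deck group is generated by
\[
\tau=T_{(4\pi\kappa,\,-4\pi\lambda)} .
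\]
On $\wt\Omega$ the functions $p,q,w$ are bounded, and $s$ is bounded above.

The model domain is $\cP=\cP_1\times\cP_2$, where
\[
\cP_1=\{(\zeta_1,w):|p|<\tfrac\pi2,\ |w|^2<\cos p\},\qquad \cP_2=\{\zeta_2:|q|<\tfrac\pi2\}.
\]
In the coordinates $u=e^{\zeta_1}$, $y=e^{\zeta_1/2}w$ the first factor is $\{\Re u>|y|^2\}$, so it is biholomorphic to the ball of $\C^{n-1}$. We record two facts. The first follows from (W4), and the second from the existence of local peak functions at strongly pseudoconvex points.
\begin{itemize}
\item[(P1)] If $s(c_j)\to-\infty$, then each compact subset of $\cP$ lies in $T_{c_j}^{-1}\wt\Omega$ for large $j$. The limit of any convergent sequence of points $Q_j\in T_{c_j}^{-1}\wt\Omega$ lies in $\ov\cP$.
\item[(P2)] A holomorphic map of a connected manifold into $\ov\Omega$ that takes a value in $b\Omega\cap\{z_1\ne0\}$ is constant.
\end{itemize}

Let $\Omega^*$ be a second worm in $\C^n$; its data are marked with a star. A lift $\wt\Phi$ of a biholomorphism $\Phi:\Omega\to\Omega^*$ satisfies $\wt\Phi\tau=(\tau^*)^{\pm1}\wt\Phi$.

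\begin{lem}\label{scal}
Let $\Phi_j:\Omega\to\Omega^*$ be biholomorphisms. Suppose that either
\begin{itemize}
\item[(a)] $N=\wt\Omega$, $O\in N$ and $c_j=0$; or
\item[(b)] $N=\cP$, $O=0$ and $s(c_j)\to-\infty$.
\end{itemize}
Assume that $\Phi_j(\varpi T_{c_j}O)$ tends to $b\Omega^*$. Let $c_j^*$ consist of the real parts of the two $\zeta$-coordinates of $\wt\Phi_j(T_{c_j}O)$. Then $s^*(c_j^*)\to-\infty$, and a subsequence of
\[
\Psi_j=T_{c_j^*}^{-1}\,\wt\Phi_j\,T_{c_j}
\]
converges locally uniformly to a biholomorphism $\Psi:N\to\cP$ with $\Psi\tau=(\tau^*)^{\pm1}\Psi$.
\end{lem}

\proof
Suppose that $s^*(c_j^*)$ is bounded below along a subsequence. Then a further subsequence of $\Phi_j\varpi T_{c_j}$ converges on $N$ to a map that sends $O$ to a point of $b\Omega^*\cap\{z_1\neq0\}$. By (P2) the limit is constant. But each of these maps sends a fixed path from $O$ to $\tau O$ to a loop along which $z_2$ winds once around the origin, and $z_2\ne0$ on $\ov{\Omega^*}$. This is a contradiction, so $s^*(c_j^*)\to-\infty$.

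The components of $\Psi_j$ have bounded imaginary parts and are bounded at $O$. So a subsequence converges to a holomorphic map $\Psi$ on $N$ with $\Psi\tau=(\tau^*)^{\pm1}\Psi$. By (P1) its values lie in $\ov\cP$.

Because of the relation with $\tau$, neither $\zeta_1\circ\Psi$ nor $\zeta_2\circ\Psi$ is constant. Hence $|q\circ\Psi|<\pi/2$. The plurisubharmonic function $(|y|^2-\Re u)\circ\Psi\le0$ has no zero: otherwise it would vanish identically, which would make $y\circ\Psi$, and then $u\circ\Psi$, constant. Thus $\Psi(N)\subset\cP$.

The inverses $\Psi_j^{-1}$ are eventually defined on each compact subset of $\cP$, and they send $\Psi_j(O)\to\Psi(O)$ to $O$. So a subsequence converges to a map $\Theta:\cP\to\ov N$ with $\Theta(\Psi(O))=O$. In case (b) the preceding argument shows that $\Theta(\cP)\subset N$. In case (a) this follows from (P2), applied to the limit of $\varpi\Psi_j^{-1}$, whose first component has no zero. Passing to the limit in $\Psi_j\Psi_j^{-1}=\mathrm{id}$ and $\Psi_j^{-1}\Psi_j=\mathrm{id}$, we find that $\Theta=\Psi^{-1}$.
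\endproof

In case (b) the limit is an automorphism of the product of a ball and a disc. Such an automorphism acts on each factor separately, except that for $n=2$ it may also exchange the factors. This is classical: after composing with automorphisms of the factors it fixes the origin, and is then linear by Cartan's theorem \cite[Chapter 5]{Na}.

\begin{prop}\label{dich}
Let $n=2$, let $\Phi:\Omega\to\Omega^*$ be a biholomorphism, and let $c^*=\Re\wt\Phi(T_c0)$. As $s(c)\to-\infty$, we have $s^*(c^*)\to-\infty$, and $T_{c^*}^{-1}\wt\Phi T_c$ converges locally uniformly on $\cP$ to one of the following maps.
\begin{itemize}
\item[(i)] The identity. Then $(\kappa^*,\lambda^*)=(\kappa,\lambda)$ and $\wt\Phi\tau=\tau^*\wt\Phi$, and we call $\Phi$ \emph{direct}.
\item[(ii)] The flip $\Sigma(\zeta_1,\zeta_2)=(\zeta_2,\zeta_1)$. Then $(\kappa^*,\lambda^*)=(\lambda,\kappa)$ and $\wt\Phi\tau=(\tau^*)^{-1}\wt\Phi$, and we call $\Phi$ \emph{dual}.
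\end{itemize}
\end{prop}

\proof
Apply Lemma \ref{scal}(b) with $\Phi_j=\Phi$. Here $\cP$ is the product of two copies of the strip $\{|\Im\zeta|<\pi/2\}$. Each component of a limit $\Psi$ is an automorphism of the strip, applied to one of the two variables. It conjugates a nonzero real translation to a real translation, so it has the form $\zeta\mapsto\pm\zeta+x$ with $x$ real. By the choice of $c^*$, $x=0$.

The relation $\Psi\tau=(\tau^*)^{\pm1}\Psi$ forces the two signs to agree. Thus $\Psi$ is one of $\pm\mathrm{id}$, $\pm\Sigma$, and the same relation gives the stated equalities between the types.

The differential $d\wt\Phi(T_c0)$ depends continuously on $c$, and the sets $\{s(c)<s_1\}$ are connected. So only one of the four limits occurs. If it were $-\mathrm{id}$ or $-\Sigma$, then $s^*\circ\wt\Phi(x,0)$ would tend to $+\infty$ as $x\to-\infty$, which is impossible.
\endproof

\begin{prop}\label{equiv}
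Let $n=2$ and $R_\phi(z)=(z_1,e^{i\phi}z_2)$. Every biholomorphism $\Phi:\Omega\to\Omega^*$ satisfies $\Phi R_\phi=R_{\pm\phi}\Phi$, with the sign $+$ if $\Phi$ is direct and $-$ if it is dual.
\end{prop}

\proof
It suffices to show that the identity component $\mathbf G$ of the automorphism group of a worm is the group of rotations $R_\phi$. The sign is then read off from the action on $\tau$.

By H. Cartan's theorem, $\Aut(\Omega)$ is a Lie group that acts properly on $\Omega$ \cite{Na}. Suppose it is not compact. Then an orbit accumulates at $b\Omega$, and Lemma \ref{scal}(a) shows that $\wt\Omega$ is biholomorphic to the bidisc, hence homogeneous. On the other hand, since $p$ and $q$ are bounded, (W3) shows that $\wt\Omega$ is biholomorphic to a bounded domain with a smooth strongly pseudoconvex boundary point. By Rosay's theorem \cite{Ro}, a bounded domain in which an orbit accumulates at such a point is biholomorphic to the ball. This is a contradiction, so $\mathbf G$ is compact.

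The orbit map $\pi_1(\mathbf G)\to\pi_1(\Omega)\cong\mathbb Z$ is onto. A compact connected Lie group of rank one with infinite fundamental group is a circle, so we only have to exclude rank at least two.

In that case a maximal torus contains a circle whose orbits are contractible in $\Omega$. Its action lifts to a circle action $\wt\Psi_\phi$ on $\wt\Omega$ that commutes with $\tau$. Each $\wt\Psi_\phi$ is therefore the lift of a direct automorphism. The holomorphic map
\[
\Theta=\frac1{2\pi}\int_0^{2\pi}\wt\Psi_\phi\,d\phi:\ \wt\Omega\to\C^2
\]
is invariant under this action. As $s(c)\to-\infty$, the differentials $d\wt\Psi_\phi(T_c0)$ tend to the identity by Proposition \ref{dich}. They are uniformly bounded, because the imaginary parts of $\wt\Psi_\phi$ are. So $d\Theta$ is invertible on some open set. The generator of the action lies in the kernel of $d\Theta$, hence vanishes identically. This contradiction completes the proof.
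\endproof

\section{Irregularity of the biholomorphic mappings}\label{sec4}

\proof[Proof of Theorem \ref{thm1}]
The interval \eqref{nu} reduces to $\{1\}$ only if $k_1=k_2=\varphi$. In every other case we choose $\nu\ne1$. Let $\Omega_1,\Omega_2$ be given by Proposition \ref{domains}, and $F$ by \eqref{F}. Then (i) and (iv) hold.

\emph{Step 1. Proof of (ii).} Fix $(p,w,q)$ with $a>0$ and $b>0$. For all sufficiently negative $s$ and all $\arg z_2$, the point $z$ with these coordinates lies in $\Omega_1$. By \eqref{Fcoord}, as $s\to-\infty$,
\[
z=\big(0,\,e^{q/(2\nu)}e^{i\arg z_2},\,0\big)+o(1),\qquad
F(z)=\big(0,\,e^{p/2}e^{-i(s/2+\arg z_2)},\,w\big)+o(1).
\]
The parameters $q$, $(p,w)$, $\arg z_2$ and $s\bmod4\pi$ can be prescribed independently. So the limits of the pairs $(z,F(z))$ are dense in $\cA_1\times\cA_2$, and this product lies in the closure of the graph of $F$. Since $|\xi_1|=|z_1|^\nu$, the cluster sets contain no other points.

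\emph{Step 2. Proof of (iii).} Here $n\ge3$ or $\nu\ne1$. Every biholomorphism between the two domains has the form $F\circ\Phi$ or $\Phi\circ F^{-1}$ with $\Phi\in\Aut(\Omega_1)$. Any limit $\Psi$ obtained from $\Phi$ by Lemma \ref{scal}(b) has the form $(\psi_1,\psi_2)$ with $\psi_j\in\Aut(\cP_j)$. For $n=2$ this uses Proposition \ref{dich} and $\nu\neq1$. In what follows we pass to a subsequence along which $\Psi$ exists.

Take first $c_j=(-j,0)$. For every $(\zeta_1,w)\in\cP_1$, the points $\varpi T_{c_j}(\zeta_1,w,0)$ tend to $(0,1,0)\in b\Omega_1$. At their images under $F\circ\Phi$, the function $t^*$ tends to $p(\psi_1(\zeta_1,w))$, by \eqref{Fcoord}. This value depends on $(\zeta_1,w)$, so $F\circ\Phi$ has no limit at $(0,1,0)$.

Now take $c_j=(0,-j)$. For every $\zeta_2\in\cP_2$, the points $F\varpi T_{c_j}(0,0,\zeta_2)$ tend to $(0,1,0)\in b\Omega_2$. At their images under $\Phi\circ F^{-1}$, the function $\nu t$ tends to $\Im\psi_2(\zeta_2)$. So $\Phi\circ F^{-1}$ has no limit at $(0,1,0)$ either.
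\endproof

\proof[Proof of Theorem \ref{thm2}]
By Proposition \ref{dich}, $\Phi=(\Phi_1,\Phi_2)$ is direct or dual. We show that these cases give (i) and (ii), respectively. We write $\kappa,\lambda,\mu$ for the parameters of $\Omega_1$, and use a star for the coordinates of image points in $\Omega_2$.

Let $\eta_j$ and $\mu_j$ be the data of $\Omega_j$. For small $x\ge0$ define $H_j(x)\ge0$ by $\eta_j(\mu_j+H_j(x))=x$. Then $H_j$ is continuous and increasing, $H_j(0)=0$, and
\begin{equation}\label{Hlow}
H_j(x)\ge c\,x^{1/k_j}.
\end{equation}

\emph{Step 1. Reduction to one variable.} Let
\[
\Pi=\{L=s+i\theta:\ s<s_1,\ |\theta-\kappa\mu|<\pi/4\},
\]
with $s_1$ very negative, and fix $t_0\in(0,\mu)$ with $\kappa(\mu-t_0)<\pi/12$. By (W4), the point $(e^L,z_2)$ lies in $\Omega_1$ for $L\in\Pi$ and $t_0\le t\le\mu$. Let $t_+(L)>\mu$ be the first value of $t$ at which it leaves $\Omega_1$. Again by (W4),
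\begin{equation}\label{exit}
t_+=\mu+H_1(x),\qquad x=x(L)=r\cos(\theta-\kappa t_+)+O(r^{k_1}).
\end{equation}
In particular $t_+\to\mu$ as $s\to-\infty$, and $r/2\le x\le2r$.

By Proposition \ref{equiv}, $\Phi_1$ and $z_2^{\mp1}\Phi_2$ are locally independent of $z_2$. So there are holomorphic functions $f,G$ on $\Pi$ such that, for $t_0\le t<t_+(L)$,
\[
L^*=f(L),\qquad \Phi_2=z_2^{\pm1}e^{G(L)},\qquad t^*=\pm t+h(L),\quad h=2\Re G .
\]
As $t$ increases to $t_+(L)$, the image tends to a point of $b\Omega_2$ whose coordinates are given by the same formulas. At this \emph{exit point}, (W4) gives
\begin{equation}\label{exit2}
r^*\cos p^*=\eta_2(t^*)+O\big((r^*)^{k_2}\big).
\end{equation}

If $\Phi$ is direct, then $p^*-p$ and $q^*-q$ depend only on $L$. If $\Phi$ is dual, the same is true of $p^*-q$ and $q^*-p$. We evaluate them at $t=t_0$, where $(p,q)$ stays in a compact subset of $(-\frac\pi2,\frac\pi2)^2$, and apply Proposition \ref{dich}. It follows that these differences tend to $0$ uniformly on $\Pi$ as $s\to-\infty$. Likewise $f'\to1$ in the direct case, and $f'\to\nu$ in the dual case.

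\emph{Step 2. The direct case.} At the exit point, $|p^*|\le\frac\pi4+o(1)$ and $t^*\to\mu$. By \eqref{exit2}, $t^*=\mu+H_2(x^*)$ with $r^*/2\le x^*\le2r^*$. Hence
\[
h(L)=H_2(x^*)-H_1(x).
\]
Put $\omega_j(s)=H_j(e^{s+2})-H_j(e^{s-2})$. Since $H_j$ is monotone and bounded, $\omega_j$ is integrable near $-\infty$.

Let $L_s=s+i\kappa\mu$. The oscillation of the harmonic function $h$ on the disc of center $L_s$ and radius $1/2$ is at most $\omega_1(s)+\omega_2(\Re f(L_s))$. So
\[
|G'(L_s)|\le C\big(\omega_1(s)+\omega_2(\Re f(L_s))\big).
\]
The right side is integrable near $-\infty$, because $f'\to1$. Thus $e^{G(L_s)}$ has a limit $\gamma$, and $|\gamma|=1$ since $h\to0$.

Along a nontangential approach to a point of the open annulus, $(p,q)$ stays in a compact subset of $(-\frac\pi2,\frac\pi2)^2$. On such sets, by Proposition \ref{dich}, $\Phi_1\to0$ and the differential of $\log(\Phi_2/z_2)$ in the variables $\zeta$ tends to $0$ as $s\to-\infty$. Therefore $\Phi_2/z_2\to\gamma$ there as well. This proves (i).

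\emph{Step 3. The dual case: no normal limits.} Along the inner normal at a point of the open annulus, $\zeta_2$ is constant and $\zeta_1-s$ is a real constant. By Proposition \ref{dich}, $d\zeta_2^*/ds\to1$. Hence $\arg\Phi_2=-\Re\zeta_2^*/(2\lambda_2)$ tends to $+\infty$. Since $\Phi_2$ is bounded away from $0$, it has no limit.

\emph{Step 4. The dual case: proof of \eqref{nu}.} We prove that $\nu(k_2-1)\le1/k_1$. The other inequality is the same statement for $\Phi^{-1}$, which is also dual. Suppose that it fails, and fix $\beta$ with
\[
1/k_1<\beta<\min\{1,\ \nu(k_2-1)\}.
\]

At the exit point $|q^*|\le\frac\pi4+o(1)$, so $\eta_2(t^*)=0$, while $p^*\to\pi/2$. Since $f'\to\nu$, we have $r^*=r^{\nu+o(1)}$. Thus \eqref{exit2} gives $p^*=\pi/2+O(r^\beta)$. On the other hand, since $\kappa_2=\lambda$,
\[
p^*=\lambda t_++\Im f-\lambda h=\frac\pi2+\lambda H_1(x)+\Im f-\lambda h .
\]
So the harmonic function $Y=h-\lambda^{-1}\Im f$ satisfies
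\begin{equation}\label{harm}
|H_1(x)-Y|\le C_0r^\beta\qquad\text{on }\Pi .
\end{equation}
We regard $x$ and $Y$ as functions of $z_1=e^L$. By \eqref{exit},
\begin{equation}\label{xlin}
x=\Re\big(z_1e^{-i\kappa\mu}\big)+o(r).
\end{equation}

Since $x\mapsto x^\beta$ is strictly concave, we can fix $\delta\in(0,1)$ so small that
\[
c_0:=(1-\delta)^\beta-\frac1{2\pi}\int_0^{2\pi}\big(1+\delta+\tfrac12\cos\phi\big)^\beta\,d\phi>0 .
\]
For $M>0$ let $x_M$ be a point where $H_1(x)-Mx^\beta$ attains its maximum on a fixed small interval $[0,x_1]$. By \eqref{Hlow} and $\beta>1/k_1$, the maximum is positive. Hence $x_M>0$, and $x_M\to0$ as $M\to\infty$.

Put $R=x_M/(1-\delta)$ and consider the circle $z_1=Re^{i\kappa\mu}(1+\frac12e^{i\phi})$. For large $M$ the closed disc that it bounds lies in the sector $e^\Pi$. By \eqref{xlin}, $x\ge x_M$ at its center, and $x\le R(1+\delta+\frac12\cos\phi)$ on the circle. We use \eqref{harm}, the mean value property of $Y$, and then the maximality of $x_M$:
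\begin{align*}
H_1(x_M)&\le\frac1{2\pi}\int_0^{2\pi}H_1\big(R(1+\delta+\tfrac12\cos\phi)\big)\,d\phi+3C_0R^\beta\\
&\le H_1(x_M)-c_0MR^\beta+3C_0R^\beta .
\end{align*}
This is false for large $M$. Hence \eqref{nu} holds, and with it \eqref{cond}.
\endproof

\section{Final remarks and open questions}\label{sec5}

For $n=2$, the worms $\Omega_1$ and $\Omega_2$ of Section~\ref{sec2} have total windings $\pi/\nu$ and $\pi\nu$. So the total winding, which governs the irregularity of the Bergman projection in \cite{Ba92,KMPS}, is a biholomorphic invariant of worms in $\C^2$ only up to this duality. By Theorem \ref{thm2}, it is a true invariant when \eqref{cond} fails. For $n\ge3$ the contrast is greater: the weakly pseudoconvex part of $b\Omega_1$ is a complex curve, while $b\Omega_2$ contains a piece of a complex hypersurface.

Our examples do not reach the case in which both boundaries are of class $C^2$, let alone $C^\infty$. Theorem \ref{thm2} shows that worms in $\C^2$ cannot produce the same phenomenon there. We do not know whether the golden ratio is also critical for general domains. Does every biholomorphism between bounded pseudoconvex domains with $C^{1,\alpha}$ boundary extend continuously when $\alpha>(\sqrt5-1)/2$?

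In case (i) of Theorem \ref{thm2} we have obtained only nontangential limits on the open annulus. Continuity on the whole closure would require an analysis near the edges of the annulus, which we have not carried out.

Lastly, Theorem \ref{thm1} allows $k_1$ to be any finite number, but not $k_1=\infty$. It would be interesting to decide whether a biholomorphism from a bounded pseudoconvex domain with $C^\infty$ boundary onto a bounded domain with $C^1$ boundary must extend continuously.

\end{document}
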